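# Convergence of the MAC scheme to weak solutions of the compressible Navier–Stokes equations for physical adiabatic exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the implicit Marker-and-Cell (MAC) scheme for the isentropic compressible Navier–Stokes equations converges, along subsequences, to a weak solution. The data are arbitrary finite-energy data, the scheme has no stabilization other than upwinding, and no bound on the numerical solution is assumed. The result holds for $\gamma>d/2$ in dimension $d=2,3$, with no relation between time step and mesh size. With a donor-cell momentum flux and a mild bound on the time step, it holds for $\gamma>4/3$ in three dimensions, which includes air. Earlier theorems of this kind in three dimensions needed $\gamma>3$. We also prove that the steady MAC scheme of Gallouët, Herbin, Latché and Maltese converges for $\gamma>3/2$, which answers their question.

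## 1. Introduction

In a bounded domain $\Omega\subset\mathbb R^d$, $d=2,3$, consider
$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad u|_{\partial\Omega}=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u+f,
\end{gathered}\tag{1.1}
$$
with $\mu>0$ and $\lambda+2\mu/d\ge0$. Ideal gases have $\gamma\le5/3$, and air has $\gamma=7/5$.

In three dimensions, global weak solutions were constructed by Lions [15] for $\gamma\ge9/5$ and by Feireisl, Novotný and Petzeltová [7] for $\gamma>3/2$. Recent preprints reach $\gamma>4/3$ on the torus (Hong, Peng and Zhu [12]) and $\gamma>9/8$ on $\mathbb R^3$ (Liu and Zhang [14]). These constructions take several limits in succession and remove an artificial pressure last. A numerical scheme has only one limit, and much less was known.

* **Time-dependent flows.** Karper [13] proved that a finite element–discontinuous Galerkin method converges to a weak solution if $\gamma>3$. For smaller $\gamma$, the known results give measure-valued limits [4, 16] or assume that a smooth solution exists [5, 10]. The recent finite volume theorem [6], for heat-conducting fluids, assumes uniform pointwise bounds on the numerical solution. I know of no theorem, for any $\gamma$, giving convergence of the time-dependent MAC scheme for (1.1) to weak solutions for general data.
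* **Steady flows.** Gallouët, Herbin, Latché and Maltese [9] proved convergence of the MAC scheme for $\gamma>3$ in three dimensions, and left the removal of this restriction as an open question. Perrin and Saleh [17] reached $\gamma>3/2$ for a different, stabilized finite volume–finite element scheme.

Theorem 1 below lowers the time-dependent threshold from $3$ to $4/3$. Theorem 2 answers the question of [9] without changing their scheme. The smallest exponents of the continuous theory ($\gamma>9/8$ in [14], and $\gamma>1$ for steady flows in [18]) are not reached.

**Method.** For small $\gamma$ one must work with bounded functions $b(\rho)$. Because of numerical diffusion, the discrete equation for $b(\rho)$ has a defect that is merely bounded in $L^1$. The usual test function $\nabla\Delta^{-1}b(\rho)$ pairs this defect with the unbounded potential $\Delta^{-1}\operatorname{div}(\rho u)$. The proof has three main ingredients.

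1. We truncate the potential, in the spirit of Boccardo and Murat [1]. The defect then costs only the height of the truncation.
2. We subtract from the momentum equation the mass equation multiplied by a smooth approximation of the limit velocity. The remaining inertial terms are small, so no commutator estimate is needed.
3. For $\gamma\le3/2$ we show that the discrete space-time mass–momentum tensor is positive up to errors controlled by the numerical dissipation. We test it with a convex function, as in Serre's compensated integrability [19]. Capping the Hessian to control the viscous term, and the resulting exponent $4/3$, are due in the continuous case to [12].

## 2. The scheme and the results

### Grid calculus

Let $\Omega$ be a bounded Lipschitz domain whose closure is a finite union of axis-parallel boxes. We use tensor-product grids such that $\overline\Omega$ is a union of cells and all cell edges have length in $[\eta h,h]$, with $\eta\in(0,\frac12]$ fixed. Extend the grid, with the same bounds, to a fixed large cube containing $\overline\Omega$, and regard this cube as a torus $\mathbb T$.

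Put $Q=(0,T)\times\Omega$. Unless stated otherwise, integrals and norms are over $\mathbb T$ or $(0,T)\times\mathbb T$, and $L^pL^q=L^p(0,T;L^q)$. Constants are independent of $h$ and of the time step $\tau$.

In each direction there are *primal intervals*, between consecutive grid points, and *dual intervals*, between consecutive midpoints. The *node* of a primal interval is its midpoint. The node of a dual interval is the grid point it contains. For $S\subset\{1,\dots,d\}$, let $X_S$ be the space of functions constant on the boxes that are dual in the directions of $S$ and primal in the others. Thus $X_\emptyset$ consists of cell values, and $X_{\{i\}}$ of values on the faces normal to $e_i$, called $i$-faces.

If $g\in X_S$, then on each box of $X_{S\triangle\{i\}}$ it takes two values $g_-,g_+$, ordered along $e_i$. Define the following elements of $X_{S\triangle\{i\}}$:
$$
[g]_i=g_+-g_-,\qquad \{g\}_i=\tfrac12(g_++g_-),\qquad D_ig=\frac{[g]_i}{\text{length of the box along }e_i},
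$$
and let $A_ig$ be the integral mean of $g$ over the box. Directly from the definitions,
$$
D_iD_j=D_jD_i,\qquad \int g'D_ig=-\int gD_ig',\qquad A_iD_jg=D_jA_ig\ \text{ for }g\in X_{\{j\}}.\tag{2.1}
$$
Put $\operatorname{div}_hv=\sum_i D_iv_i$ and $\Delta_h=\sum_i D_i^2$.

Multilinear interpolation of the nodal values shows that the Poincaré, Sobolev and Morrey inequalities hold on each $X_S$, with $D$ in place of $\nabla$. It also gives $\|g(\cdot+y)-g\|_p\le C(|y|+h)\|Dg\|_p$. Replacing $|g|$ by its maximum over a bounded number of neighbouring boxes changes $L^p$ norms by at most a constant factor. We use these standard facts freely.

Discrete functions are constant on the intervals $(t_{n-1},t_n]$, where $t_n=n\tau$ and $T/\tau\in\mathbb N$. Write $\check g(t)=g(t-\tau)$ and $\partial_\tau g=(g-\check g)/\tau$. For smooth $\varphi$, let $\hat\varphi$ denote its samples at the times $t_n$ and at the nodes of whichever grid the formula requires. Then $D_j\hat\varphi\to\partial_j\varphi$ uniformly, and
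$$
|D_j(\hat\varphi g)-\hat\varphi D_jg|\le C_\varphi(|g_-|+|g_+|),\qquad |\partial_\tau(\hat\varphi g)-\hat\varphi\,\partial_\tau g|\le C_\varphi|\check g|.\tag{2.2}
$$

### The scheme

A discrete density $\rho\in X_\emptyset$ is positive in $\Omega$ and zero outside. A discrete velocity has components $u_i\in X_{\{i\}}$, with $u_\sigma=0$ unless the face $\sigma$ separates two cells of $\Omega$. On an $i$-face let $\rho^{\rm up}=\rho_-$ if $u_i\ge0$, and $\rho^{\rm up}=\rho_+$ otherwise. Set
$$
p=\rho^\gamma,\quad F_i=\rho^{\rm up}u_i,\quad m_i=(A_i\rho)u_i,\quad \Pi_{ij}=(A_iF_j)\{u_i\}_j-\tfrac12\kappa_{ij}[u_i]_j .\tag{2.3}
$$
We allow three momentum fluxes:

* *centred*: $\kappa_{ij}=0$;
* *upwind*: $\kappa_{ij}=|A_iF_j|$;
* *donor-cell*: $\kappa_{ij}=A_i|F_j|$.

The last two agree wherever the two mass fluxes averaged in $A_iF_j$ have the same sign. In the donor-cell flux each of these two mass fluxes is upwinded separately. This gives the following property.

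**(M)** Each value of the donor-cell $\Pi_{ij}$ is a convex combination of two products $\rho_Ku_\sigma u_{\sigma'}$. Here $K$ is the upwind cell of one of the two mass fluxes, $\sigma$ is an $i$-face of $K$, and $\sigma'$ is a $j$-face of $K$.

The viscous form is
$$
\mathcal A(u,v)=\mu\sum_{i,j}\int c_{ij}D_ju_iD_jv_i+(\mu+\lambda)\int\operatorname{div}_hu\operatorname{div}_hv .
$$
The weights satisfy $C^{-1}\le c_{ij}\le C$, and $c_{ij}=1$ on boxes not meeting $\partial\Omega$. They account for the usual half-cell differences at the wall.

Let $f_{h,i}$ be the average of $f_i$ over the space-time boxes of $X_{\{i\}}$. The scheme is
$$
\partial_\tau\rho+\operatorname{div}_hF=s,\tag{2.4}
$$
$$
\int\Big(\partial_\tau m\cdot v-\sum_{i,j}\Pi_{ij}D_jv_i-p\operatorname{div}_hv\Big)+\mathcal A(u,v)=\int f_h\cdot v\tag{2.5}
$$
for all discrete velocities $v$.

In the **time-dependent scheme**, $s=0$. In the **steady scheme**, nothing depends on time and
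$$
s=-\varepsilon_h(\rho-M/|\Omega|)\mathbf 1_\Omega,\qquad M>0,\quad 0<\varepsilon_h=o(h).
$$
With the centred flux, and $\varepsilon_h$ a multiple of a power of the mesh size with exponent greater than one, this is the scheme of [9].

### Results

Let $f\in L^2(Q)^d$ and $\rho_0\ge0$, and assume
$$
E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big)<\infty,\qquad P(z)=\frac{z^\gamma}{\gamma-1}.
$$
Let $E=\int(\frac12\rho|u|^2+P(\rho))$, and let $E_h$ be the same expression for a discrete solution. We assume
$$
\rho_h^0\to\rho_0\ \text{ and }\ m_h^0\to m_0\ \text{ in }L^1,\qquad \limsup E_h^0\le E_0 .\tag{2.6}
$$
For example, let $\rho^0_h$ be the cell average of $\rho_0+h$ in $\Omega$, and on interior faces let $m^0_{h,i}$ be $A_i$ applied to the cell averages of $m_{0,i}$. Jensen's inequality gives the energy condition.

A *weak solution* is a pair with $0\le\rho\in L^\infty L^\gamma$, $u\in L^2H^1_0(\Omega)$ and $\rho|u|^2\in L^\infty L^1$ that satisfies three conditions.

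* After extension by zero,
$$
\partial_tB(\rho)+\operatorname{div}(B(\rho)u)+(\rho B'(\rho)-B(\rho))\operatorname{div}u=0\tag{2.7}
$$
weakly on $[0,T)\times\mathbb R^d$, with initial value $B(\rho_0)$. This is required for $B(z)=z$ and for all $B\in C^1[0,\infty)$ that are constant for large $z$.
* The momentum equation holds weakly on $[0,T)\times\Omega$, with initial value $m_0$.
* For almost every $t$,
$$E(t)+\int_0^t\!\!\int\big(\mu|\nabla u|^2+(\mu+\lambda)(\operatorname{div}u)^2\big)\le E_0+\int_0^t\!\!\int f\cdot u .$$

**Theorem 1.** *Let $h,\tau\to0$, and assume (2.6) and one of the following.*

* **(A)** *$d\in\{2,3\}$ and $\gamma>d/2$, with any of the three fluxes.*
* **(B)** *$d=3$ and $4/3<\gamma\le3/2$, with the donor-cell flux, and $\tau\le Ch^a$ for some $a>\frac{21(3-2\gamma)}{4\gamma}$.*

*Then the time-dependent scheme has a solution. Every sequence of solutions has a subsequence such that*
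$$
\begin{gathered}
\rho_h\to\rho\ \text{ in }L^1(Q)\cap L^\gamma_{\rm loc}(Q),\qquad \sqrt{\rho_h}\,u_h\to\sqrt\rho\,u\ \text{ in }L^2_{\rm loc}(Q),\\
(u_h,Du_h)\rightharpoonup(u,\nabla u)\ \text{ in }L^2,
\end{gathered}
$$
*where $(\rho,u)$ is a weak solution of (1.1).*

For $\gamma=7/5$ the condition in (B) is $a>3/4$, so the usual choice $\tau\sim h$ is allowed.

**Theorem 2.** *Let $d=3$, $\gamma>3/2$ and $f\in L^2(\Omega)^3$, with any of the three fluxes. Put $\gamma_*=\min(2\gamma,3\gamma-3)$. For small $h$ the steady scheme has a solution. Every sequence of solutions with $h\to0$ has a subsequence such that $u_h\to u$ and $Du_h\rightharpoonup\nabla u$ in $L^2$, and $\rho_h\to\rho$ in $L^q$ for all $q<\gamma_*$. The limit $(\rho,u)\in L^{\gamma_*}\times H^1_0$ has mass $M$. It satisfies the steady form of (2.7) in $\mathcal D'(\mathbb R^3)$ and the steady momentum equation in $\mathcal D'(\Omega)$.*

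We omit the index $h$ in computations on a fixed grid.

## 3. Energy estimates and existence

For $b$ with $b(0)=0$, put
$$g_b(z)=b(z)-zb'(z),\qquad R_b(x,y)=b(x)-b(y)-b'(y)(x-y).$$
Multiplying (2.4) by $b'(\rho)$ gives
$$
\partial_\tau b(\rho)+\operatorname{div}_h(b(\rho^{\rm up})u)=\mathcal M_b:=g_b(\rho)\operatorname{div}_hu-\mathcal R_b+b'(\rho)s.\tag{3.1}
$$
All terms vanish outside $\Omega$, and on a cell $K\subset\Omega$
$$
\mathcal R_b=\frac{R_b(\check\rho_K,\rho_K)}\tau+\sum_{\sigma\text{ inflow face of }K}\frac{|\sigma|}{|K|}\,|u_\sigma|\,R_b(\rho^{\rm up}_\sigma,\rho_K).
$$
By (2.1), mass is also balanced on the dual grids:
$$
\partial_\tau A_i\rho+\sum_jD_jA_iF_j=A_is.\tag{3.2}
$$

Take $v=u$ in (2.5). Use $\{u_i\}_jD_ju_i=\frac12D_j(u_i^2)$ and $\int(A_i\rho)u_i^2=\int\rho u_i^2$, together with (3.2) and with (3.1) for $b=P$. This gives
$$
\begin{aligned}
\partial_\tau E_h+\mathcal A(u,u)&+\int\Big(\mathcal R_P+\frac{\check\rho|u-\check u|^2}{2\tau}+\frac12\sum_{i,j}\kappa_{ij}[u_i]_jD_ju_i\Big)\\
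&=\int f_h\cdot u+\int s\big(P'(\rho)-\tfrac12|u|^2\big).
\end{aligned}\tag{3.3}
$$
In the steady case, (2.4) gives $\int\rho=M$, so $\int sP'(\rho)\le0$ by monotonicity. Also
$$-\int s|u|^2\le\varepsilon_hM\|u\|_\infty^2\le C\varepsilon_hh^{-1}\|Du\|_2^2,$$
which is absorbed by $\mathcal A(u,u)$ for small $h$.

**Existence.** For given $u$, one step of (2.4) is a linear system for $\rho$. After the rows are multiplied by $|K|$, its matrix has nonpositive off-diagonal entries and is strictly diagonally dominant by columns. It therefore has a unique solution $\rho(u)$, which is positive in $\Omega$ and continuous in $u$.

Insert $\rho(u)$ in (2.5). The residual, evaluated at $v=u$, is the left side of (3.3) minus the right side. This is positive for large $\|Du\|_2$, so Brouwer's theorem gives a solution. The same argument applies to the steady scheme.

**Uniform bounds.** Define $U\in X_\emptyset$ by $U_K=\max_{\sigma\subset\partial K}|u_\sigma|$. Then $\int\rho U^2\le2\int\rho|u|^2$. For the time-dependent scheme, (3.3) gives
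$$
\sup_t\int(\rho^\gamma+\rho U^2)+\iint(|Du|^2+\mathcal R_P)\le C,\tag{3.4}
$$
$$
\iint\check\rho|u-\check u|^2\le C\tau,\qquad\iint\kappa_{ij}[u_i]_j^2\le Ch.\tag{3.5}
$$

For the steady scheme, (3.3) bounds $\|Du\|_2$ and $\int\mathcal R_P$. To bound the pressure, let $r=\gamma_*/\gamma\in(1,2]$. Every cell function $\xi$ with zero mean on $\Omega$ equals $\operatorname{div}_hv$ for a discrete velocity with $\|Dv\|_{r'}\le C\|\xi\|_{r'}$. This follows from Bogovskii's lemma and the $W^{1,r'}$ stability of face averaging [8, 9].

Let $p_\Omega$ be the mean of $p$ over $\Omega$. Since $\frac1{\gamma r}+\frac13\le\frac1r$, testing (2.5) with these $v$ yields
$$
\|p-p_\Omega\|_{L^r(\Omega)}\le C(1+\|\Pi\|_r)\le C(1+\|\rho\|_{\gamma r}\|u\|_6^2)\le C(1+\|p\|_r^{1/\gamma}).
$$
On at least half of $\Omega$ we have $\rho\le2M/|\Omega|$, so $p_\Omega\le C(1+\|p-p_\Omega\|_{L^r(\Omega)})$. Hence $\|\rho\|_{\gamma_*}\le C$.

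From now on we regard steady solutions as time-independent functions on $(0,1)$, with an arbitrary step $\tau\to0$. They satisfy (3.4), and $s\to0$ in $L^\infty L^\gamma$.

**Numerical dissipation.** By homogeneity, $R_P(x,y)\ge c(x-y)^2\max(x,y)^{\gamma-2}$. With integrands set to zero outside $\Omega$, (3.4) therefore gives
$$
\begin{gathered}
\iint|u_i|[\rho]_i^2\max(\rho_-,\rho_+)^{\gamma-2}\le Ch,\\
\iint(\rho-\check\rho)^2\max(\rho,\check\rho)^{\gamma-2}\le C\tau .
\end{gathered}\tag{3.6}
$$
The same lower bound shows that $|x-y|\le\epsilon(1+x+y)+C_\epsilon R_P(x,y)$ for every $\epsilon>0$. Hence
$$
u_i[\rho]_i\to0\quad\text{in }L^1.\tag{3.7}
$$

Let $\mathcal B$ be the set of smooth bounded $b$ on $[0,\infty)$ with $b(0)=0$ and $b''\in C_c(0,\infty)$. By Taylor's formula,
$$
\|\mathcal R_b\|_1\le C\sup(|b''|/P'')\qquad(b\in\mathcal B).\tag{3.8}
$$
In particular, $\mathcal M_b$ is bounded in $L^1$.

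## 4. Two tools

On each $X_S$, let $\Delta_h^{-1}$ invert $\Delta_h$ on functions of mean zero and annihilate constants. It commutes with the $D_i$.

**Lemma 3.** *For $1<p<\infty$, $\|D_iD_j\Delta_h^{-1}g\|_p\le C_p\|g\|_p$. For $1<r<d/(d-1)$, $\|D_i\Delta_h^{-1}g\|_r\le C_r\|g\|_1$.*

*Proof.* Extend $\mathcal T=D_iD_j\Delta_h^{-1}$ to $L^2(\mathbb T)$ by first averaging onto $X_S$. By (2.1), $\sum_{i,j}\|D_iD_jv\|_2^2=\|\Delta_hv\|_2^2$, so $\mathcal T$ is bounded on $L^2$. Its adjoint has the same form. By duality and Fefferman–Stein interpolation between $L^2$ and BMO [3], it suffices to bound $\mathcal T:L^\infty\to\mathrm{BMO}$.

Suppose $\Delta_hv=0$ on a cube $2J$, where $J$ has side $R\ge C_0h$ and $C_0$ is large. Test with $\chi^2v$, where $\chi$ is a grid cutoff. The identity $[v][\chi^2v]=[\chi v]^2-v_+v_-[\chi]^2$ gives Caccioppoli's inequality. It applies to all differences of $v$, since they are also discrete harmonic. Using it three times, and then the embeddings $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$, we get
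$$
\sup_J|Dv|\le CR^{-1-d/2}\|v\|_{L^2(2J)}.
$$

Now let $|g|\le1$, and let $J$ have side at least $C_0h$. Split
$$g=g\mathbf 1_{8J}+\sum_{k\ge3}g_k,\qquad g_k=g\mathbf 1_{2^{k+1}J\setminus2^kJ}.$$
The $L^2$ bound controls the mean of $|\mathcal T(g\mathbf 1_{8J})|$ over $J$. The function $\mathcal Tg_k$ is discrete harmonic on $2^{k-1}J$. By the gradient estimate and the $L^2$ bound, its oscillation on $J$ is at most $C2^{-k}$. Summing bounds the mean oscillation of $\mathcal Tg$ on $J$. On a smaller cube, the oscillation of a grid function is controlled by its mean oscillation on a surrounding cube of side comparable to $h$. This proves the first assertion.

By Morrey's inequality, $D_i\Delta_h^{-1}$ then maps $L^{r'}$ to $L^\infty$ for $r'>d$. The second assertion is the dual statement. ∎

Call a sequence $v_h$ *compact in time* if it is bounded in $L^\infty L^1$ and the functions $t\mapsto\int v_h\varphi$ are precompact in $L^1(0,T)$ for each $\varphi\in C^\infty([0,T]\times\mathbb T)$. The next lemma is a form of [15, Lemma 5.1].

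**Lemma 4.** *Let $1<p_1,p_2<\infty$. Suppose $v_h\rightharpoonup v$ in $L^{p_1}L^{p_2}$ and $z_h\rightharpoonup z$ in $L^{p_1'}L^{p_2'}$. Assume that $v_h$ is compact in time and that, for spatial mollifiers $\eta_\epsilon$,*
$$\lim_{\epsilon\to0}\limsup_h\|z_h*\eta_\epsilon-z_h\|_{L^{p_1'}L^{p_2'}}=0 .$$
*Then $\iint v_hz_h\to\iint vz$.*

*Proof.* Replace $z_h$ by $z_h*\eta_\epsilon$ and move the mollifier to $v_h$. The functions $v_h*\eta_\epsilon$ are uniformly bounded and converge in $L^1(0,T)$ for every $x$. So they converge strongly in $L^{p_1}L^{p_2}$. Let $h\to0$, then $\epsilon\to0$. ∎

The assumption on $z_h$ holds if $Dz_h$ is bounded in $L^{p_1'}L^{p_2'}$. By interpolation, it holds for $u_h$ in $L^2L^\beta$ whenever $\beta<2^*$, where $2^*=6$ for $d=3$ and $2^*=\infty$ for $d=2$. For the same reason $[u_i]_j\to0$ in $L^2L^\beta$.

## 5. The convection term

In Sections 5–7 we assume:

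**(H)** *For some $q>d/2$, the densities $\rho_h$ are bounded in $L^q_{\rm loc}(Q)$.*

In case (A) and in Theorem 2 this holds with $q=\gamma$. In case (B) it is proved in Section 8, independently of Sections 5–7.

Define $\alpha$ by $\frac1\alpha=\frac12+\frac1{2q}$. Since $q>d/2$, we can choose $\beta<2^*$ with
$$\frac1{r_1}:=\frac1\alpha+\frac1\beta<1.$$
Fix $1<r<\min(r_1,\frac d{d-1})$. On a face, $|F|$ and $|m|$ are at most the larger of the two adjacent values of $\rho U$. By (3.4), (H) and Hölder's inequality, locally in $Q$,
$$
\rho U,\ F,\ m\ \text{ are bounded in }L^{2q}L^\alpha,\qquad \Pi\ \text{ is bounded in }L^{r_1}.\tag{5.1}
$$
Globally, $F$ and $m$ are bounded in $L^\infty L^{2\gamma/(\gamma+1)}$, and $\Pi$ is bounded in $L^2L^1$. The last bound follows from Hölder's inequality if $\gamma>d/2$, and from (M) in case (B).

Test (2.4), (3.1) and (2.5) with sampled smooth functions and apply Helly's theorem. This shows that $\rho_h$, $b(\rho_h)$ and $\psi m_h$ are compact in time, for $b\in\mathcal B$ and $\psi\in C_c^\infty(Q)$.

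Pass to a subsequence such that $\rho_h$ generates a Young measure, $\rho_h\rightharpoonup\rho$, and $u_h\rightharpoonup u$. An overline denotes a weak limit. By (2.1), $Du_h\rightharpoonup\nabla u$. Since $u=0$ outside $\Omega$, we have $u\in L^2H_0^1(\Omega)$. As $\gamma'<2^*$, Lemma 4 and (3.7) give, in distributions,
$$
\rho_hu_h,\ F_h,\ m_h\to\rho u,\qquad b(\rho_h^{\rm up})u_h\to\overline b\,u .\tag{5.2}
$$
Apply Lemma 4 to $\psi m_h$ and $u_h$, noting that $\int\hat\psi m_iu_i=\int\hat\psi\rho u_i^2$. This gives
$$
\rho_h|u_h|^2\to\rho|u|^2\quad\text{in }\mathcal D'(Q).\tag{5.3}
$$
In particular, $\rho|u|^2\in L^\infty L^1$.

Fix $0\le\chi\in C_c^\infty(Q)$. For a smooth vector field $W$, define the discrete functions
$$
w_i=\hat\chi\,(A_i\rho)(u_i-\hat W_i),\qquad Y_{ij}=\hat\chi\,(\Pi_{ij}-\hat W_iA_iF_j).\tag{5.4}
$$

**Lemma 5.** *For every $\epsilon_0>0$ there is a smooth $W$ with*
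$$\limsup_h\big(\|w\|_{L^2L^\alpha}+\|Y\|_r\big)\le\epsilon_0 .$$
*Moreover, $\Pi_h\rightharpoonup\rho u\otimes u$ in $L^r_{\rm loc}(Q)$.*

*Proof.* Let $0<\epsilon<1$. Truncate the limit velocity $u$ and then mollify it. By dominated convergence, we obtain a smooth $W$ with
$$
\|u-W\|_{L^2L^\beta}+\|\sqrt\rho\,(u-W)\|_{L^{4q'}L^2}\le\epsilon .
$$
Let $Q'=I\times\Omega'\Subset Q$ be a neighbourhood of $\operatorname{supp}\chi$, and put $y_h(t)=\|\sqrt{\rho_h}(u_h-W)\|_{L^2(\Omega')}$.

Expanding the square and using (5.2) and (5.3) gives $\limsup\|y_h\|_{L^2(I)}\le C\epsilon$. Since $\rho_h$ is compact in time, $\int\rho_h|W|^2\to\int\rho|W|^2$ in $L^{2q'}(0,T)$. With (3.4), this gives $\limsup\|y_h\|_{L^{4q'}(I)}\le C$, where $C$ does not depend on $\epsilon$. By Hölder's inequality,
$$
\|w\|_{L^2L^\alpha}\le C\|\rho_h\|_{L^q(Q')}^{1/2}\|y_h\|_{L^{2q'}(I)}+o(1).
$$
By interpolation, the upper limit of the right side tends to zero with $\epsilon$.

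Next, $\kappa_{ij}\le A_i|F_j|$ gives
$$|Y_{ij}|\le\hat\chi\,A_i|F_j|\,\max_\pm|u_{i,\pm}-\hat W_i| .$$
Thus $\limsup\|Y\|_{r_1}\le C$, independently of $\epsilon$. Each value of $|F_j|$ here is at most $\rho_KU_K$ for a nearby cell $K$. At any point of $K$, the last factor is at most $|u_h-W|+C_W(h+\tau)$ plus a bounded number of nearby jumps of $u_h$. These jumps tend to zero in $L^2L^\beta$. Therefore
$$
\limsup\|Y\|_1\le C\limsup\iint_{Q'}\rho_hU_h|u_h-W|\le C\epsilon .
$$
Interpolation between $L^1$ and $L^{r_1}$ proves the first assertion.

The second follows from the $L^1$ estimate. Indeed $A_iF_j\rightharpoonup\rho u_j$, and $\rho u_jW_i\to\rho u_ju_i$ in $L^1$ as $\epsilon\to0$. ∎

## 6. The pressure and the effective viscous flux

Put $\nu=2\mu+\lambda>0$, $G=p-\nu\operatorname{div}_hu$ and $N_{ij}=D_ju_i-D_iu_j$. Near $\operatorname{supp}\chi$, for small $h$, equation (2.5) reads
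$$
\partial_\tau m_i+\sum_jD_j(\Pi_{ij}-\mu N_{ij})+D_iG=f_{h,i}.
$$
Multiply by $\hat\chi$, and subtract (3.2) multiplied by $\hat\chi\hat W_i$. By (2.2),
$$
\partial_\tau w_i+\sum_jD_j(Y_{ij}-\mu\hat\chi N_{ij})+D_i(\hat\chi G)=l_i .
$$
Here $l$ is supported near $\operatorname{supp}\chi$. It is bounded by $C_{\chi,W}$ times a sum of neighbouring values of
$$\rho,\quad|m|,\quad|F|,\quad|\Pi|,\quad p,\quad|Du|,\quad|f_h|,\quad|s|.$$

Apply $\sum_i\Delta_h^{-1}D_i$. The term containing $N$ vanishes by antisymmetry, and we obtain
$$
\hat\chi G=-\partial_\tau\phi+Z+\ell,\tag{6.1}
$$
where
$$
\phi=\Delta_h^{-1}\operatorname{div}_hw,\qquad Z=-\sum_{i,j}D_iD_j\Delta_h^{-1}Y_{ij},\qquad \ell=\Delta_h^{-1}\operatorname{div}_hl+\frac1{|\mathbb T|}\int\hat\chi G .
$$
By Lemma 3, with constants independent of $W$,
$$
\|\phi\|_{L^2L^\alpha}+\|D\phi\|_{L^2L^\alpha}\le C\|w\|_{L^2L^\alpha},\qquad\|Z\|_r\le C\|Y\|_r.\tag{6.2}
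$$

The next lemma handles the $L^1$ defect in (3.1).

**Lemma 6.** *Let $\zeta$ be a bounded measurable function of $t$ with values in $X_\emptyset$, supported in $(0,T-\tau)$, and let $\delta>0$. There is a function $0\le\theta\le1$ such that*
$$|\{\theta\ne1\}|\le2\|\zeta\|_1/\delta,\qquad \iint(1-\theta)\partial_\tau\zeta=0,$$
*and, for all $b\in\mathcal B$,*
$$
\Big|\iint\theta\,b(\rho)\,\partial_\tau\zeta\Big|\le\|D\zeta\|_{L^2L^\alpha}\|b(\rho^{\rm up})u\|_{L^2L^{\alpha'}}+\delta\|\mathcal M_b\|_1 .
$$

*Proof.* Let $S(z)=\max(-\delta,\min(z,\delta))$. Put $\theta=(S(\zeta)-S(\check\zeta))/(\zeta-\check\zeta)$, with $\theta=1$ where $\zeta=\check\zeta$. Then $\theta=1$ wherever $|\zeta|,|\check\zeta|\le\delta$, and $\theta\,\partial_\tau\zeta=\partial_\tau S(\zeta)$. This gives the first two claims.

By summation by parts and (3.1),
$$
\iint b(\rho)\,\partial_\tau S(\zeta)=-\iint S(\check\zeta)\,\partial_\tau b(\rho)=-\iint DS(\check\zeta)\cdot b(\rho^{\rm up})u-\iint S(\check\zeta)\mathcal M_b .
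$$
Now use $|DS(\zeta)|\le|D\zeta|$ and $|S|\le\delta$. ∎

**Proposition 7.** *For some $\epsilon>0$, $p_h$ is bounded in $L^{1+\epsilon}_{\rm loc}(Q)$.*

*Proof.* Take $W=0$. By (3.4) and (5.1), $l$ is bounded in $L^rL^1$, so $\ell$ is bounded in $L^r$ by Lemma 3. Thus (6.1) has the form $\hat\chi p=\Gamma-\partial_\tau\phi$, with $\Gamma$ bounded in $L^r$.

For $k\ge1$ let $b(z)=b_1(z/k)$, where $b_1$ is smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $|\{\rho(t)>k\}|\le C/k$, Hölder's inequality and (3.8) give
$$
\|b(\rho^{\rm up})u\|_{L^2L^{\alpha'}}\le Ck^{-1/r_1'},\qquad\|\mathcal M_b\|_1\le Ck^{-1/2}.
$$
Apply Lemma 6 with $\zeta=\phi$ and $\delta=k^{1/4}$:
$$
\begin{aligned}
\iint_{\{\rho>2k\}}\hat\chi p&\le\iint\hat\chi p\,(1-\theta+\theta b(\rho))\\
&=\iint\Gamma(1-\theta+\theta b(\rho))-\iint\theta\, b(\rho)\,\partial_\tau\phi\\
&\le C\big(k^{-1/(4r')}+k^{-1/r_1'}+k^{-1/4}\big).
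\end{aligned}
$$
Multiply by a small positive power of $k$ and sum over dyadic $k$. ∎

Decrease $r>1$ so that $p_h$ is bounded in $L^r_{\rm loc}(Q)$. Then, for each fixed $W$, the functions $l$, $\ell$, $D\ell$ and $\partial_\tau\phi$ are bounded in $L^r$.

**Proposition 8.** *For every $b\in\mathcal B$, $\iint\chi\,G_h\,(b(\rho_h)-\overline b)\to0$.*

*Proof.* Write $v_h=b(\rho_h)-\overline b$, which is uniformly bounded. We may replace $\chi$ by $\hat\chi$. We may also assume that the integrals converge, and then pass to further subsequences freely.

Fix $\epsilon_0>0$, choose $W$ by Lemma 5, and insert (6.1). By (6.2), $\limsup|\iint Zv_h|\le C\epsilon_0$. By Lemma 4, $\iint\ell v_h\to0$.

Let $\phi^\epsilon$ be the mollification of $\phi$ in time at a small scale $\epsilon$, and put $\zeta=\phi-\phi^\epsilon$. Then
$$
\iint v_h\,\partial_\tau\phi=\iint v_h\,\partial_\tau\phi^\epsilon-\iint\overline b\,\partial_\tau\zeta+\iint b(\rho_h)\,\partial_\tau\zeta .
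$$

For fixed $\epsilon$, the functions $\partial_\tau\phi^\epsilon$ and $D\partial_\tau\phi^\epsilon$ are bounded in $L^2L^\alpha$. So the first term tends to zero by Lemma 4.

Let $\Psi$ be the weak limit of $\partial_\tau\phi$ in $L^r$. The second term tends to $-\iint\overline b(\Psi-\Psi^\epsilon)$, which vanishes as $\epsilon\to0$.

For the third term, note that $\|\partial_\tau\phi\|_1$ is the total variation of $\phi$ in time. Hence $\|\zeta\|_1\le C_W\epsilon$. Also $\|\partial_\tau\zeta\|_r\le C_W$ and $\limsup\|D\zeta\|_{L^2L^\alpha}\le C\epsilon_0$. Write $1=\theta+(1-\theta)$ and use Lemma 6:
$$
\limsup_h\Big|\iint b(\rho_h)\,\partial_\tau\zeta\Big|\le C\epsilon_0+C\delta+C_W(\epsilon/\delta)^{1/r'}.
$$
The constants $C$ do not depend on $W$. Let $\epsilon\to0$, then $\delta\to0$, then $\epsilon_0\to0$. ∎

## 7. Strong convergence of the density

This section adapts Feireisl's oscillation argument [7] so that it tolerates the defect $\mathcal R_b$.

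At each $(t,x)$, let $X,X'$ be independent random variables distributed according to the Young measure. Then $\rho=\mathbb EX$. Put $\mathcal V=\frac12\mathbb E|X-X'|^2$. For $g\in\mathcal B$, Propositions 7 and 8 give, almost everywhere,
$$
\mathcal C_g:=\overline{g(\rho)\operatorname{div}u}-\overline g\operatorname{div}u=\frac1{2\nu}\,\mathbb E\big[(X^\gamma-X'^\gamma)(g(X)-g(X'))\big].\tag{7.1}
$$
Only countably many $g$ are used below, so one subsequence serves for all. Since $\mathcal C_g$ is the weak limit of $(g(\rho_h)-\overline g)\operatorname{div}_hu_h$,
$$
\|\mathcal C_g\|_1\le C\|\operatorname{Var}g(X)\|_1^{1/2}.\tag{7.2}
$$

**Step 1: $\mathcal V\in L^1$.** Choose $g_k$ with $g_k(0)=0$, $g_k'\in C_c^\infty(0,\infty)$, $0\le g_k'\le1$, and $g_k'=1$ on $[1/k,k]$. Then $g_k(z)\to z$. The inequality $|x^\gamma-y^\gamma|\ge|x-y|^\gamma$, (7.1) and Jensen's inequality give
$$
\nu\,\mathcal C_{g_k}\ge(\operatorname{Var}g_k(X))^{(\gamma+1)/2}.\tag{7.3}
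$$
Together with (7.2), this bounds $\|\operatorname{Var}g_k(X)\|_1$ uniformly in $k$. By Fatou's lemma, $\mathcal V\in L^1$.

**Step 2: the limit is renormalized.** In the time-dependent case, extend the limits to $t<0$ by $X=\rho_0$ and $u=0$. This encodes the initial condition. By (2.6) and (5.2), the continuity equation holds in the limit. For $b\in\mathcal B$, (3.1) gives
$$
\partial_t\overline b+\operatorname{div}(\overline bu)=\overline{g_b}\operatorname{div}u+\mathcal C_{g_b}+\mathfrak m_b .\tag{7.4}
$$
Here the measure $\mathfrak m_b$ is the limit of $-\mathcal R_b$. Its mass is bounded by (3.8), and it is nonnegative if $b$ is concave.

Take $b(z)=\mathsf T_j(z)=j\mathsf T(z/j)$, where $\mathsf T\in\mathcal B$ is concave and $\mathsf T(z)=z$ on $[0,1]$. Put $\rho^{(j)}=\overline{\mathsf T_j}$ and $g^{(j)}=g_{\mathsf T_j}$. Then $\rho^{(j)}\to\rho$ almost everywhere, and $\mathfrak m_{\mathsf T_j}$ has mass at most $Cj^{1-\gamma}$.

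Let $B\in C^1[0,\infty)$ be constant for large $z$. Mollify (7.4) in space and in time, and multiply by $B'$ evaluated at the mollified function. Remove first the time mollifier and then the space mollifier. Since $\rho^{(j)}$ is bounded and $u\in L^2H^1$, the DiPerna–Lions commutator [2] tends to zero in $L^1$. We find that the left side of (2.7), with $\rho^{(j)}$ in place of $\rho$, equals
$$
B'(\rho^{(j)})\Big(\overline{g^{(j)}}\operatorname{div}u+\mathcal C_{g^{(j)}}\Big)
$$
plus a measure of mass at most $C\|B'\|_\infty j^{1-\gamma}$.

These terms vanish as $j\to\infty$, for the following reasons.

* We have $0\le\overline{g^{(j)}}\le\rho^{(j)}$ and $\overline{g^{(j)}}\to0$ almost everywhere. So $B'(\rho^{(j)})\overline{g^{(j)}}$ tends to zero boundedly.
* The $g^{(j)}$ are uniformly Lipschitz and tend to zero pointwise. By Step 1 and dominated convergence, $\operatorname{Var}g^{(j)}(X)\to0$ in $L^1$. By (7.2), $\mathcal C_{g^{(j)}}\to0$ in $L^1$.

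This proves (2.7).

**Step 3: $\mathcal V=0$.** Define $b_k$ by $b_k(0)=0$ and $b_k'(z)=\int_z^\infty g_k'(y)\,dy/y$. Then $b_k\in\mathcal B$ is concave and $g_{b_k}=g_k$. Subtract (2.7) with $B=b_k$ from (7.4) with $b=b_k$, and integrate over $\mathbb T$:
$$
\frac d{dt}\int\big(\overline{b_k}-b_k(\rho)\big)\ge\int\mathcal C_{g_k}+\int\big(\overline{g_k}-g_k(\rho)\big)\operatorname{div}u .
$$
In the time-dependent case, the integral on the left is zero for $t<0$ and nonpositive for $t>0$, by concavity. In the steady case it is constant. In both cases,
$$
\iint\mathcal C_{g_k}\le\iint|\overline{g_k}-g_k(\rho)|\,|\operatorname{div}u| .
$$
The integrand on the right tends to zero almost everywhere, and it is at most $\mathcal V^{1/2}|\operatorname{div}u|\in L^1$. So the right side tends to zero. By (7.3) and Fatou's lemma, $\mathcal V=0$.

**Proof of Theorems 1 and 2, given (H).** We have shown that $\rho_h\to\rho$ in measure. The stated convergences of the density follow from Section 3 and Proposition 7. In particular, $p_h\to\rho^\gamma$ in $L^1_{\rm loc}(Q)$. The sequence $\sqrt{\rho_h}u_h$ converges weakly to $\sqrt\rho\,u$, and (5.3) makes this convergence strong in $L^2_{\rm loc}(Q)$. In the steady case, $u_h\to u$ in $L^2$ by the translation estimate.

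Test (2.5) with $\hat\varphi$, where $\varphi\in C_c^\infty([0,T)\times\Omega)^d$, and sum by parts in time. In the steady case use a time-independent $\varphi$. All terms converge by (2.6), (5.2) and Lemma 5. A layer $0<t<\delta$ contributes only $O(\delta^{1/2})$ to the terms containing $\Pi$ and $p$, since both are bounded in $L^2L^1$. This gives the momentum equation.

For the energy inequality, sum (3.3) in time and discard the numerical dissipation. Average over the final time in a short interval, use lower semicontinuity, and shrink the interval. ∎

## 8. The density bound for $4/3<\gamma\le3/2$

Assume (B), and put
$$
a_0=\frac9{2\gamma}-3\in\Big[0,\frac38\Big),\qquad\Theta_h=h^{2/5}+(\tau h^{-a_0})^{2/5}.
$$
The condition on the time step says that $a>\frac72a_0$. Since also $\frac25>\frac38$, we have $\Theta_h\le Ch^{a_1}$ for some $a_1>a_0$.

**Proposition 9.** *For $Q'\Subset Q$, small $h$ and all $k\ge1$,*
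$$|Q'\cap\{\rho_h>k\}|\le Ck^{-\gamma}(k^{-1/6}+\Theta_h).$$

This implies (H). Indeed, $\rho_h\le Ch^{-3/\gamma}$ by (3.4). So for $\frac32<q<\gamma+\frac16$,
$$
\iint_{Q'}\rho_h^q\le C+C\Theta_h\,h^{-3(q-\gamma)/\gamma}.
$$
As $q\downarrow\frac32$, the exponent $3(q-\gamma)/\gamma$ tends to $a_0<a_1$. The right side is therefore bounded for $q$ close to $\frac32$.

### 8.1 A convex test function

The following lemma is a space-time variant of the capped transport map of [12]. The variational argument is Gangbo's [11].

**Lemma 10.** *Let $\mathcal O\subset\mathbb R^n$ be bounded and of positive measure, let $\mathsf B\subset\mathbb R^n$ be a convex body, and let $\mathsf M$ be a positive definite matrix. There is a convex $\Phi_0\in C^{1,1}(\mathbb R^n)$ with $\nabla\Phi_0\in\mathsf B$ and $\nabla^2\Phi_0\le\mathsf M$ such that, at almost every point of $\mathcal O$,*
$$
\operatorname{tr}(\mathsf M^{-1}\nabla^2\Phi_0)\ge1\qquad\text{or}\qquad\det\nabla^2\Phi_0\ge|\mathsf B|/|\mathcal O| .
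$$

*Proof.* A linear change of variables reduces to $\mathsf M=I$. Let $\mathsf X=\overline{\mathcal O}-\mathsf B$ be the compact set of differences. For $\varphi\in C(\mathsf X)$, put $\varphi^*(y)=\max_{x\in\mathsf X}(x\cdot y-\varphi(x))$ and
$$
\mathcal J(\varphi)=\frac1{|\mathcal O|}\int_{\mathcal O}\min_{x\in\mathsf X}\Big(\varphi(x)+\frac{|z-x|^2}2\Big)dz+\frac1{|\mathsf B|}\int_{\mathsf B}\varphi^*(y)\,dy .
$$
The functional $\mathcal J$ is continuous and invariant under adding constants.

The function $\tilde\varphi(x)=\max_{y\in\mathsf B}(x\cdot y-\varphi^*(y))$ satisfies $\tilde\varphi\le\varphi$ on $\mathsf X$ and $\tilde\varphi^*=\varphi^*$ on $\mathsf B$. So $\mathcal J(\tilde\varphi)\le\mathcal J(\varphi)$. The functions $\tilde\varphi$ are uniformly Lipschitz. Hence $\mathcal J$ has a minimizer with $\varphi=\tilde\varphi$. This formula extends $\varphi$ to a convex function on $\mathbb R^n$ with $\partial\varphi\subset\mathsf B$.

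Let $\Phi_0(z)=\min_{x\in\mathbb R^n}(\varphi(x)+\frac12|z-x|^2)$ be the Moreau envelope, and let $\pi(z)$ be the unique minimizing point. Then
$$
0\le\nabla^2\Phi_0\le I,\qquad\nabla\Phi_0(z)=z-\pi(z)\in\partial\varphi(\pi(z)),\qquad\pi^{-1}(x)=x+\partial\varphi(x).
$$
In particular, $\pi(\mathcal O)\subset\mathsf X$. For almost every $y\in\mathsf B$, the maximum defining $\varphi^*(y)$ is attained at a unique point $x(y)$, and $y\in\partial\varphi(x(y))$.

Differentiate $\mathcal J(\varphi+\epsilon\zeta)$ at $\epsilon=0$, for $\zeta\in C(\mathsf X)$. This shows that $\pi$ and $x(\cdot)$ push the normalized Lebesgue measures of $\mathcal O$ and $\mathsf B$ forward to the same measure.

Let $\mathcal O'\subset\mathcal O$ be a compact set on which $\nabla\Phi_0$ is differentiable and both alternatives fail. For $z\in\mathcal O'$, the matrix $\nabla\pi(z)=I-\nabla^2\Phi_0(z)$ is invertible. So the convex set $\pi^{-1}(\pi(z))$ is $\{z\}$, which means $\partial\varphi(\pi(z))=\{\nabla\Phi_0(z)\}$. By the area formula,
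$$
\frac{|\mathcal O'|}{|\mathcal O|}\le\frac{|\{y\in\mathsf B:x(y)\in\pi(\mathcal O')\}|}{|\mathsf B|}\le\frac{|\nabla\Phi_0(\mathcal O')|}{|\mathsf B|}\le\frac1{|\mathsf B|}\int_{\mathcal O'}\det\nabla^2\Phi_0 .
$$
This forces $|\mathcal O'|=0$. ∎

### 8.2 The discrete tensor is almost positive

For $g\in X_S$, let $I_jg$ pass linearly in $x_j$ from $g_-$ to $g_+$ across each box of $X_{S\triangle\{j\}}$. Let $I_tg=\vartheta g+(1-\vartheta)\check g$, where $\vartheta=(t-t_{n-1})/\tau$ on $(t_{n-1},t_n]$. Then $\partial_jI_j=D_j$ and $\partial_tI_t=\partial_\tau$. Away from $\partial\Omega$, the scheme therefore gives exact equations in the sense of distributions:
$$
\begin{gathered}
\partial_tI_t\rho+\sum_j\partial_jI_jF_j=0,\\
\partial_tI_tm_i+\sum_j\partial_j(I_j\Pi_{ij}-\mathsf S_{ij})+\partial_iI_ip=f_{h,i}.
\end{gathered}\tag{8.1}
$$
The interpolated viscous stress $\mathsf S$ is bounded in $L^2$, and $I_ip\ge cp$ by mesh regularity. Define the errors
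$$
\mathcal E_i=I_tm_i+I_iF_i-2I_t(\rho u_i),\qquad\mathcal E_{ij}=I_j\Pi_{ij}-I_t(\rho u_iu_j),
$$
where products of piecewise constant functions are taken pointwise.

Let $\mathsf K=(t_{n-1},t_n]\times K$ denote a space-time cell. Write $\mathsf K\sim z$ if $\mathsf K$ lies within a fixed number of cells of $z=(t,x)$.

**Lemma 11.** *On each $Q''\Subset Q$, for small $h$, there is a function $\omega$, constant on space-time cells, such that*
$$
0\le\omega\le C\rho U,\qquad|\mathcal E_i(z)|\le C\sum_{\mathsf K\sim z}\omega_{\mathsf K},\qquad\iint_{Q''}(U\omega+|\mathcal E_{ij}|)\le C\Theta_h .
$$

*Proof.* At a point $z$, each of $I_tm_i$, $I_iF_i$ and $I_t(\rho u_i)$ is a convex combination of products $\rho_Ku_\sigma$. Here $\sigma$ is an $i$-face of $K$, and the cells lie near $z$ in one row parallel to $e_i$.

By (M), $I_j\Pi_{ij}$ and $I_t(\rho u_iu_j)$ are convex combinations of products $\rho_Ku_\sigma u_{\sigma'}$. Here the cells lie near $z$ in one layer parallel to $e_i$ and $e_j$, or in one row if $i=j$.

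Any two products of the same kind are joined by a bounded number of the following moves.

* Replace a face by the opposite face of the same cell.
* Cross a face $\sigma$ occurring in the product to the adjacent cell. If $i\ne j$, the other face is translated along with the cell. If $i=j$, use this move only when $\sigma'=\sigma$.
* Change the time level by one.

Define $\omega_{\mathsf K}$ as the sum of all the following quantities charged to $\mathsf K$, with ties broken arbitrarily.

1. $|u_\sigma|\,|\rho_K-\rho_{K'}|$, for $\sigma$ between $K$ and $K'$, charged to the denser cell.
2. $\rho_K|[u_i]_i|$, charged to $K$.
3. $|\rho_K-\check\rho_K|\,U_{\mathsf K}$, where $\mathsf K$ is the denser of the two time levels, charged to that level.
4. $\min(\rho_K,\check\rho_K)|u_\sigma-\check u_\sigma|$, for $\sigma\subset\partial K$, charged to the time level with the larger $U$.

Each quantity is at most $2\rho_{\mathsf K}U_{\mathsf K}$. We use the elementary inequality
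$$|\rho y-\rho'y'|\le(\rho-\rho')|y|+\rho'|y-y'|\qquad(\rho\ge\rho'\ge0).$$
It shows that a move changes $\rho_Ku_\sigma$ by at most $\sum\omega_{\mathsf K}$, the sum being over the cells involved. A move changes $\rho_Ku_\sigma u_{\sigma'}$ by at most $C\sum U_{\mathsf K}\omega_{\mathsf K}$, apart from one further term. Crossing an $i$-face $\sigma$ with $i\ne j$ also costs
$$|u_\sigma|\min(\rho_K,\rho_{K'})|[u_j]_i|\le|F_\sigma||[u_j]_i|\le C\kappa_{ji}|[u_j]_i| ,$$
and symmetrically for a $j$-face. By (3.5) and the Cauchy–Schwarz inequality, this term has integral $O(h^{1/2})$. It remains to bound the four contributions to $\iint U\omega$.

*Type 1.* By (3.6), the contribution is at most $Ch^{1/2}(\iint\rho^{2-\gamma}U^3)^{1/2}$. Moreover,
$$
\int\rho^{2-\gamma}U^3\le\|\rho U^2\|_1^{2-\gamma}\,\|U\|_{(2\gamma-1)/(\gamma-1)}^{2\gamma-1}.
$$
The right side is bounded in $L^1(0,T)$, because $\frac{2\gamma-1}{\gamma-1}\le6$ and $2\gamma-1\le2$. The contribution is $O(h^{1/2})$.

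*Type 2.* Let $\sigma$ be the $i$-face of $K$ with the larger $|u_\sigma|$, so that $|[u_i]_i|\le2|u_\sigma|$. If $\rho_\sigma^{\rm up}<\rho_K/2$, the charge is at most four times a type 1 charge of the same cell.

On the remaining cells, $\rho|[u_i]_i|^3\le8\kappa_{ii}[u_i]_i^2$, whose integral is $O(h)$ by (3.5). Those with $\rho\le h^{-6/5}$ contribute at most
$$h^{-3/5}\|[u_i]_i\|_2\|\sqrt\rho\,U\|_2\le Ch^{2/5}.$$
By Hölder's inequality with exponents $3,2,6$, those with $\rho>h^{-6/5}$ contribute at most
$$
Ch^{1/3}\Big(\iint_{\{\rho>h^{-6/5}\}}\rho\Big)^{1/6}\le Ch^{1/3+(\gamma-1)/5}\le Ch^{2/5}.
$$

*Type 3.* On the denser cell put $\xi=|\rho_K-\check\rho_K|/\rho_{\mathsf K}\le1$. We have
$$\xi\rho U^2=(\rho U^2)^{2/5}(\xi^{5/2}\rho^{3/2})^{2/5}(U^6)^{1/5}.$$
Apply Hölder's inequality in space and then in time. By (3.6) and $\|\rho\|_\infty^{3/2-\gamma}\le Ch^{-a_0}$,
$$
\iint\xi\rho U^2\le C\Big(\iint\xi^{5/2}\rho^{3/2}\Big)^{2/5}\le C\Big(h^{-a_0}\iint\xi^2\rho^\gamma\Big)^{2/5}\le C(\tau h^{-a_0})^{2/5}.
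$$

*Type 4.* By (3.4), (3.5) and the Cauchy–Schwarz inequality, the contribution is at most $C\tau^{1/2}\le C\Theta_h$. ∎

### 8.3 Proof of Proposition 9

**The test function.** Let $\chi=\chi_0^N$, where $0\le\chi_0\in C_c^\infty(Q)$ equals $1$ near $\overline{Q'}$ and the integer $N$ satisfies $N\min(1,a)\ge3$. Then
$$
\chi(z)\le C(\chi(z')+h^3)\qquad\text{if }z'\in\mathsf K\sim z.\tag{8.2}
$$
Let $\mathcal O$ be the union of the space-time cells on which $\chi=1$ and $\rho>k$. We may assume that it is nonempty. Put
$$
\Lambda=k^{1/3},\qquad L=\Lambda^{1/2}+\Lambda\Theta_h,\qquad\Lambda_0=4\Lambda(k^\gamma+\|u\|_\infty^2).
$$
The number $\Lambda_0$ depends on $h$, but no constant below depends on it. Apply Lemma 10 in $\mathbb R^4$ with
$$\mathsf B=[-L,L]\times[-1,1]^3,\qquad\mathsf M=\operatorname{diag}(\Lambda_0,\Lambda,\Lambda,\Lambda).$$

Let $\Phi$ be the convolution of $\Phi_0$ with the probability density proportional to
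$$\exp\big(-\sqrt{1+t^2/\tau^2+|x|^2/h^2}\,\big).$$
Write $H=\nabla^2\Phi$, with index $0$ for time, and let $H'$ be its spatial block. Then $|\partial_t\Phi|\le L$, $|\partial_i\Phi|\le1$, $H\ge0$ and $H'\le\Lambda I$. Consequently,
$$
\iint_QH_{00}\le CL,\qquad\iint_Q|H'|^2\le\Lambda\iint_Q\operatorname{tr}H'\le C\Lambda.\tag{8.3}
$$
The kernel changes by a bounded factor over a bounded number of cells. So, as quadratic forms,
$$
H(z)\le CH(z')\ \ (z'\in\mathsf K\sim z),\qquad H(z)\ge\frac c{|\mathsf K|}\int_{\mathsf K}\nabla^2\Phi_0\ \ (z\in\mathsf K).\tag{8.4}
$$

**Upper bound.** Test the equations (8.1) with $\chi\partial_t\Phi$ and $\chi\partial_i\Phi$, and add. The force and the terms containing derivatives of $\chi$ are $O(L)$, because all the fields in (8.1) are bounded in $L^1$. The viscous term is $O(\Lambda^{1/2})$ by (8.3). With $V=(1,u)$, we obtain
$$
\iint\chi\Big(I_t(\rho V\otimes V):H+\sum_i(I_ip)H_{ii}+\sum_i\mathcal E_iH_{0i}+\sum_{i,j}\mathcal E_{ij}H_{ij}\Big)\le CL .
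$$
The sum of the first two terms in the bracket is at least $\vartheta\rho H(V,V)+cp\operatorname{tr}H'$. By Lemma 11, the last term contributes at most $C\Lambda\Theta_h\le CL$ in absolute value.

We absorb the third term. Let $V_{\mathsf K}=(1,u_{\mathsf K})$ be the value of $V$ on one spatial octant of $\mathsf K$. For a spatial vector $y$ with $|y|\le\omega_{\mathsf K}\le C\rho_{\mathsf K}U_{\mathsf K}$, the Cauchy–Schwarz inequality for $H$ gives
$$
|H(e_0,y)|\le|H(V_{\mathsf K},y)|+\Lambda|u_{\mathsf K}||y|\le\epsilon\rho_{\mathsf K}H(V_{\mathsf K},V_{\mathsf K})+C_\epsilon\Lambda U_{\mathsf K}\omega_{\mathsf K}.
$$
By (8.2) and (8.4), we may move the point at which $\chi H$ is evaluated into that octant and average there with weight $\vartheta$. Lemma 11 then gives
$$
\iint\chi\Big|\sum_i\mathcal E_iH_{0i}\Big|\le C\epsilon\iint(\chi+h^3)\,\vartheta\rho H(V,V)+C_\epsilon\Lambda\Theta_h .
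$$
Since $\rho\le Ch^{-3}$ and $H(V,V)\le2H_{00}+2\Lambda|u|^2$, the part with weight $h^3$ is $O(L)$ by (8.3). Choosing $\epsilon$ small, we conclude that
$$
\iint\chi\,\vartheta\,\big(\rho H(V,V)+p\operatorname{tr}H'\big)\le CL.\tag{8.5}
$$

**Lower bound.** Let $V=(1,v)$ be a constant vector with $|v|\le\|u\|_\infty$, and put
$$\mathsf A=kV\otimes V+k^\gamma\operatorname{diag}(0,1,1,1).$$
Then $\det\mathsf A=k^{1+3\gamma}$. By Lemma 10, at almost every point of $\mathcal O$ one of the following holds.

* $\Delta_x\Phi_0\ge\Lambda/2$.
* $\partial_t^2\Phi_0\ge\Lambda_0/2$. Then $\nabla^2\Phi_0(V,V)\ge\frac12\partial_t^2\Phi_0-\Lambda|v|^2\ge k^\gamma\Lambda$.
* $\det\nabla^2\Phi_0\ge L/|\mathcal O|$. Then $\mathsf A:\nabla^2\Phi_0\ge(k^{1+3\gamma}L/|\mathcal O|)^{1/4}$, by the arithmetic–geometric mean inequality.

In all three cases,
$$
\mathsf A:\nabla^2\Phi_0\ge c\min\big\{k^{\gamma+1/3},\ (k^{1+3\gamma}L/|\mathcal O|)^{1/4}\big\}.
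$$
By (8.4), the same lower bound holds for $\mathsf A:H$ everywhere on $\mathcal O$, for every such $v$. Take $v=u(z)$ at each $z\in\mathcal O$ and use (8.5):
$$
|\mathcal O|\min\big\{k^{\gamma+1/3},\ (k^{1+3\gamma}L/|\mathcal O|)^{1/4}\big\}\le CL .
$$
Whichever term attains the minimum,
$$|\mathcal O|\le CLk^{-\gamma-1/3}=Ck^{-\gamma}(k^{-1/6}+\Theta_h).$$
This proves Proposition 9. Hence (H) holds in case (B), and the proof of Theorem 1 is complete. ∎
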